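\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}
\newtheorem{Ex}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\br}{\mathbb R}
\newcommand{\ba}{\backslash}
\newcommand{\G}{\Gamma}
\renewcommand{\P}{\mathcal P}
\renewcommand{\S}{\mathbb S^2}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\operatorname}
\newcommand{\Curv}{\op{Curv}}
\newcommand{\sk}{\op{sk}}
\newcommand{\dep}{\op{dep}}
\newcommand{\cp}{\op{cap}}
\newcommand{\dist}{\op{dist}}
\newcommand{\BMS}{\op{BMS}}

\begin{document}

\title[Counting visible circles without geometric finiteness]
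{Counting visible circles on the sphere without geometric finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the circles of spherical curvature less than $T$ in a packing invariant under a Kleinian group, allowing the Bowen-Margulis-Sullivan measure or the skinning size to be infinite. For every finitely generated group and every packing by finitely many orbits of disjoint disks, the count is $T^\delta$ times a slowly varying function, and each limit distribution of the circles is a conformal measure. We show by an example that the limit distribution need not be unique.
\end{abstract}

\maketitle

\section{Introduction}
A circle $C$ on the unit sphere $\S\subset\br^3$ with spherical radius $0<\theta(C)\le\pi/2$ has spherical curvature $\Curv(C)=\cot\theta(C)$. Following Oh and Shah \cite{OS1}, we call any family $\P$ of circles a circle packing, even if the circles cross. It is locally finite if each bound on the curvature leaves finitely many circles. For $E\subset\S$ put
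$$N_T(\P,E)=\#\{C\in\P: C\cap E\neq\emptyset,\ \Curv(C)<T\},\qquad N_T(\P)=N_T(\P,\S).$$
The problem of finding the growth of these numbers goes back to Mumford, Series and Wright \cite{MSW}.

We regard $\S$ as the boundary of the hyperbolic ball $\B$ with center $o$. Kleinian groups are assumed torsion-free and non-elementary. For such a group $\G$, let $\Lambda$ be the limit set, $\Omega=\S-\Lambda$, $\delta$ the critical exponent, and $M=\G\ba\B$. A {\it $\G$-packing} is an infinite, locally finite, $\G$-invariant circle packing with finitely many $\G$-orbits. A finite measure $\nu$ on $\Lambda$ is {\it conformal} if the measures $d\nu_x(\xi)=e^{-\delta\beta_\xi(x,o)}d\nu(\xi)$ satisfy $\gamma_*\nu_x=\nu_{\gamma x}$ for $\gamma\in\G$, where $\beta$ is the Busemann function.

\begin{Def}[Skinning size \cite{OS1}]
Let $\hat C\subset\B$ be the plane bounded by $C$, $\pi_C$ the orthogonal projection to $\hat C$, and $\G_C$ the stabilizer of $C$. For a conformal measure $\nu$, set
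$$\sk_\nu(\P)=\sum_{C\in\G\ba\P}\int_{\G_C\ba(\S-C)}e^{\delta\beta_\xi(o,\pi_C(\xi))}\,d\nu(\xi).$$
\end{Def}

The main theorem of \cite{OS1} is the formula
\begin{equation}\label{os}
N_T(\P,E)\sim\frac{\sk_\nu(\P)}{\delta\,|m^{\BMS}|}\,\nu(E)\,(2T)^\delta\qquad\text{when }\nu(\partial E)=0,
\end{equation}
where $\nu$ is the Patterson-Sullivan measure and $m^{\BMS}$ the associated Bowen-Margulis-Sullivan measure. It is proved there for geometrically finite $\G$ under any of three hypotheses, one being that the circles bound open disks in $\Omega$. The most general form of the result, stated for the plane in \cite{OS2}, requires $|m^{\BMS}|$ and $\sk_\nu(\P)$ to be finite. The first requirement excludes every finitely generated group that is not geometrically finite. This paper treats the cases where these requirements fail.

A positive function $f$ is {\it regularly varying of index $\alpha$} if $f(sT)/f(T)\to s^\alpha$ as $T\to\infty$ for each $s>0$, and {\it slowly varying} if $\alpha=0$. A {\it limit distribution} of $\P$ is a weak limit, along a sequence $T\to\infty$, of the uniform probability measures on the centers of the circles of curvature less than $T$. If there is only one, say $\nu$, then $N_T(\P,E)/N_T(\P)\to\nu(E)$ for all Borel sets $E$ with $\nu(\partial E)=0$.

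\begin{Def}
Let $w(x)=\#\{C\in\P: d(x,\hat C)\le1\}$. We call $\P$ {\it tempered} if, for each $\eta>0$, the function $w(x)e^{-\eta d(o,x)}$ is bounded on the preimage in $\B$ of the thick part of $M$.
\end{Def}

\begin{Thm}\label{m1}
Let $\G$ be finitely generated and geometrically infinite, so that $\delta=2$, and let $\P$ be a $\G$-packing.
\begin{enumerate}
\item If $\P$ is tempered, then $N_T(\P)=T^2L(T)$ with $L$ slowly varying, and every limit distribution of $\P$ is conformal.
\item If each circle of $\P$ bounds an open disk in $\Omega$, then $\P$ is tempered and $L(T)\to0$.
\end{enumerate}
\end{Thm}

If the circles of a $\G$-packing bound disjoint open disks, these disks lie in $\Omega$. For such packings and for {\it every} finitely generated $\G$, the function $N_T(\P)$ is therefore regularly varying of index $\delta$. It is asymptotic to a multiple of a power of $T$ if and only if $\G$ is geometrically finite.

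One would like to conclude further that $N_T(\P,E)\sim\nu(E)N_T(\P)$ for a single measure $\nu$, as in \eqref{os}. This is false.

\begin{Thm}\label{m2}
There are a finitely generated Kleinian group $\G$ without parabolic elements and a $\G$-packing $\P$, whose circles bound disjoint closed disks in $\Omega$, such that $N_T(\P,E)/N_T(\P)$ has no limit for some round disk $E$.
\end{Thm}

The example has two degenerate ends and more than one conformal probability measure. When there is only one such measure, \eqref{os} extends even to infinitely generated groups, with $(2T)^\delta/(\delta|m^{\BMS}|)$ replaced by
$$n(T)=\#\{\gamma\in\G:\cosh d(o,\gamma o)<T\}.$$
Recall that $\xi\in\Lambda$ is {\it radial} if a ray toward $\xi$ returns to a fixed compact subset of $M$ at arbitrarily large times. A parabolic fixed point $p$ is {\it bounded} if its stabilizer $\G_p$ acts cocompactly on $\Lambda-\{p\}$. We consider the condition
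\begin{equation}\label{star}
\text{every limit point on a circle of $\P$ is radial or bounded parabolic.}
\end{equation}
It holds for all packings when $\G$ is geometrically finite \cite{BM}.

\begin{Thm}\label{m3}
Let $\G$ be any Kleinian group with $\delta>1$, and $\P$ a $\G$-packing satisfying \eqref{star}. Then $N_T(\P)$ is regularly varying of index $\delta$, $N_T(\P)\asymp n(T)$, and every limit distribution of $\P$ is conformal. If $\G$ has a unique conformal probability measure $\nu$, then $0<\sk_\nu(\P)<\infty$ and
$$N_T(\P,E)\sim\sk_\nu(\P)\,\nu(E)\,n(T)\qquad\text{when }\nu(\partial E)=0.$$
The range $\delta>1$ is optimal: for each $0<\delta\le1$ there are a group of exponent $\delta$ and a packing satisfying \eqref{star} for which $N_T(\P)$ is not regularly varying.
\end{Thm}

Here and below, $f\sim cg$ means $f/g\to c$, also when $c=0$. The slowly varying factor can be computed for ends modelled on a fibered manifold (see Definition \ref{per}).

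\begin{Thm}\label{m4}
Let $\G$ be finitely generated, without parabolic elements, and with $\Omega\ne\emptyset$. Suppose that $M$ has exactly one degenerate end, and that this end is asymptotically periodic. Then $\G$ has a unique conformal probability measure $\nu$, and there is $c_\G>0$ such that for all $\G$-packings satisfying \eqref{star},
$$N_T(\P,E)\sim c_\G\,\sk_\nu(\P)\,\nu(E)\,\frac{T^2}{(\log T)^{3/2}}\qquad\text{when }\nu(\partial E)=0 .$$
\end{Thm}

Finally we complete the geometrically finite case. If $p\in C\in\P$ is a parabolic fixed point and $\G_p$ does not preserve $C$, we call $b=\G_pC$ a {\it bouquet} at $p_b=p$. The curvatures of its members have the form $|j+\alpha|\kappa(b)$, $j\in\mathbb Z$, with $\kappa(b)>0$. For geometrically finite $\G$, the skinning size is infinite exactly when $\delta\le1$ and $\P$ contains a bouquet \cite{OS2}. The orders of growth in the next theorem are stated in \cite[Remark 1.5]{OS2}; we supply the constants and the distribution.

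\begin{Thm}\label{m5}
Let $\G$ be geometrically finite with conformal probability measure $\nu$, and let $\P$ be a $\G$-packing containing a bouquet.
\begin{enumerate}
\item If $\delta=1$ and $\nu(\partial E)=0$, then
$$N_T(\P,E)\sim\frac{4\,\nu(E)\,T\log T}{|m^{\BMS}|}\sum_{b \bmod \G}\frac1{\kappa(b)}\int_{\G_{p_b}\ba(\S-\{p_b\})}\frac{d\nu(\xi)}{1-p_b\cdot\xi}.$$
\item If $\delta<1$, then $\omega=\sum_b\frac{2}{\kappa(b)}\op{Dirac}(p_b)$, summed over all bouquets, is a finite measure, and $N_T(\P,E)\sim\omega(E)\,T$ when $\omega(\partial E)=0$.
\end{enumerate}
\end{Thm}

\begin{Rmk}
We do not know whether every $\G$-packing of a finitely generated group is tempered, even when the circles are disjoint but nested. For finitely generated groups, the packings that neither are tempered nor satisfy \eqref{star} are the only ones left untreated, and we know no example of one. We obtain no error terms.
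\end{Rmk}

\begin{Ex}
\begin{enumerate}
\item For a degenerate group on the boundary of the Maskit slice (see \cite{MSW}), $\Omega$ is a union of disjoint round disks. Theorem \ref{m1} counts these disks, with no assumption on the geometry of the end.
\item A group of divergence type has a unique conformal probability measure \cite[Cor. 1.8]{Ro}. This includes all finitely generated groups with $\Lambda=\S$ (\cite{Ca2}, with \cite{Ag,CG}). Their tempered packings are thus equidistributed with respect to area.
\item Let $\G$ be finitely generated without parabolic elements, and let the circles bound disks in $\Omega$. A ray in $\hat C$ toward a limit point stays near the boundary of the convex hull of $\Lambda$, which is compact modulo $\G$. Hence \eqref{star} holds. If moreover $\G$ is geometrically infinite and $M$ has positive injectivity radius, then Theorem \ref{m3} and Boulanger's estimate $n(T)\asymp T^2(\log T)^{-3/2}$ \cite{Bo} give the order of $N_T(\P)$.
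\end{enumerate}
\end{Ex}

The first asymptotic circle count is due to Kontorovich and Oh \cite{KO}. Parkkonen and Paulin \cite{PP} extended \eqref{os} to orbits of other sets, and error terms were obtained in \cite{Pa,KL,Ed} among others; see the survey \cite{Oh}. All these works have $|m^{\BMS}|<\infty$. With infinite measure, orbits of points have been counted for abelian covers \cite{PS} and, under a polynomial lower bound on the heat kernel, by Boulanger \cite{Bo}; see also \cite{Br}.

Section \ref{orbit} uses the spectral method of Lax and Phillips \cite{LP}, as \cite{Bo,Br} do. The main step toward Theorem \ref{m1} is Proposition \ref{key}, a ratio inequality modelled on that of Avez for random walks \cite{Av}. Its proof combines local entropy averages \cite{HS}, a drift function \cite{EM}, and the idea of drawing extra invariance from geometric limits \cite{LL}. In Theorem \ref{m2} the relative weight of two ends oscillates, as it does in Kozma's graph on which ratios of heat kernels do not converge \cite{Ko}.

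\section{Preliminaries and counting in the light cone}\label{prelim}
Let $\la v,v'\ra=v_0v_0'-v_1v_1'-v_2v_2'-v_3v_3'$ on $\br^4$. We identify $\B$ with $\{x:\la x,x\ra=1,\ x_0>0\}$, so that $o=(1,0,0,0)$ and $\cosh d(x,y)=\la x,y\ra$. We identify $\xi\in\S$ with $(1,\xi)$, so that $\la\xi,x\ra=e^{\beta_\xi(x,o)}$. The light cone is $\mathcal L=\{r\xi:r>0,\ \xi\in\S\}$. To a circle $C$ with center $\zeta$ and radius $\theta$ we attach the vector $v_C=(\cot\theta,\zeta/\sin\theta)$. Then $\la v_C,v_C\ra=-1$, $v_{\gamma C}=\pm\gamma v_C$, and
$$\sinh d(x,\hat C)=|\la v_C,x\ra|,\qquad e^{\beta_\xi(\pi_C(\xi),o)}=|\la v_C,\xi\ra| .$$

For a finite measure $\nu$ on $\S$, let $d\tilde\nu(r\xi)=\delta r^{\delta-1}dr\,d\nu(\xi)$. Then $\nu_x(A)$ is the $\tilde\nu$-measure of $\{r\xi:\xi\in A,\ \la r\xi,x\ra<1\}$. Thus a measure $\nu$ on $\Lambda$ is conformal if and only if $\tilde\nu$ is $\G$-invariant. For a family $W$ of vectors put $\mu^W_T=\sum_{v\in W}\op{Dirac}(v/T)$, and write $\mu_T^\P$ when $W=\{v_C:C\in\P\}$. If $\mu^\P_{T_j}/N_{T_j}(\P)\to\tilde\nu$ vaguely on $\br^4$, then $\nu$ is the limit distribution of $\P$ along $T_j$, and $N_{sT_j}(\P)/N_{T_j}(\P)\to s^\delta$.

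The following form of Karamata's argument recovers distribution from counting at all base points.

\begin{Lem}\label{cone}
Let $W$ be a locally finite family of vectors with $v_0\ge0$ and $|\la v,v\ra|\le1$, which is $\G$-invariant up to signs and whose directions accumulate only in $\Lambda$. Suppose that $T_j,a_j\to\infty$ and
$$a_j^{-1}\,\#\{v\in W:|\la v,x\ra|<sT_j\}\to\Phi(x)s^\delta\qquad\text{for all }x\in\B,\ s>0.$$
Then $\mu^W_{T_j}/a_j\to\tilde\nu$ for a conformal measure $\nu$ with $|\nu_x|=\Phi(x)$. A conformal measure is determined by the function $x\mapsto|\nu_x|$.
\end{Lem}
\begin{proof}
The measures are locally bounded, and the vectors $v/T_j$ counted for given $x$ and $s$ lie in a fixed compact set. So any vague limit $\mu$ lives on $\mathcal L\cup\{0\}$ and satisfies $\mu\{v:\la v,x\ra<s\}=\Phi(x)s^\delta$. In particular $\mu\{0\}=0$, and for $t>0$,
$$\int e^{-\la v,tx\ra}d\mu(v)=\Phi(x)\,t^{-\delta}\int_0^\infty e^{-s}s^\delta ds .$$
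The vectors $tx$ fill an open set. By uniqueness of the Laplace transform, $\mu$ is determined by $\Phi$ and is homogeneous of degree $\delta$. Hence $\mu=\tilde\nu$ for a measure $\nu$ on $\Lambda$. For fixed $\gamma\in\G$, only finitely many $v\in W$ have $(\gamma v)_0\le0$, so $\mu$ is $\G$-invariant.
\end{proof}

We also use upper half-space coordinates $(z,h)\in\mathbb C\times(0,\infty)$. A point $(z,h)$ of the convex hull of $\Lambda$ satisfies $\dist(z,\Lambda)\le h$. The orbit $\G o$ lies at bounded distance from this hull, and every plane of a $\G$-packing passes at bounded distance from $\G o$. Therefore
\begin{equation}\label{near}
\text{a circle of $\P$ of Euclidean radius $r$ lies within $O(r)$ of $\Lambda$.}
\end{equation}
Local finiteness means that the surface $\Sigma=\bigsqcup_{C\in\G\ba\P}\G_C\ba\hat C$ maps properly to $M$. For each $C\in\P$, we regard $\pi_C(x)$ also as a point of $\Sigma$.

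A small Margulis constant is fixed throughout. The thin part of $M$ lifts to a disjoint union of horoballs at parabolic fixed points and tubes around axes. If $\infty$ is a parabolic fixed point, then $\G_\infty$ consists of translations and $\G o$ has bounded height.

We will use Potter's bounds \cite[Thm. 1.5.6]{BGT}: if $f$ is regularly varying of index $\alpha$ and $\eta>0$, then $f(sT)\le2\max(s^{\alpha+\eta},s^{\alpha-\eta})f(T)$ once $T$ and $sT$ are large.

\section{Regular variation of the orbital counting function}\label{orbit}

\begin{Thm}\label{orb}
Suppose that $\delta>1$, or that $\G$ is geometrically finite. Then $n(T)$ is regularly varying of index $\delta$. Every sequence tending to infinity has a subsequence $T_j$ such that, for all $y\in\B$,
$$\mu^{\G y}_{T_j}/n(T_j)\to\widetilde{\nu^y}$$
with $\nu^y$ a nonzero conformal measure. If $\nu$ is the only conformal probability measure, then $\nu^y=|\nu_y|\,\nu$.
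\end{Thm}
\begin{proof}
We first show that each $n_{x,y}(T)=\#\{\gamma:\la x,\gamma y\ra<T\}$ is regularly varying of index $\delta$. For geometrically finite $\G$ this follows from Roblin's formula \cite[Ch. 4]{Ro}
\begin{equation}\label{roblin}
n_{x,y}(T)\sim\frac{|\nu_x|\,|\nu_y|}{\delta\,|m^{\BMS}|}(2T)^\delta .
\end{equation}
Let $\delta>1$. The spectrum of $-\Delta$ on $L^2(M)$ has bottom $\delta(2-\delta)$ \cite{Su2}. Write its points as $1-s^2$, with $s\in[0,\delta-1]\cup i\br$. The operator $K_t$ with kernel $\#\{\gamma:d(x,\gamma y)<t\}$ is the function of $\Delta$ given by the Selberg transform (see \cite{LP})
$$k_t(s)=4\pi\int_0^t\frac{\sinh sr}{s}\,\sinh r\,dr .$$
Fix $0<\eta<\delta-1$. Uniformly for $s\in[\delta-1-\eta,\delta-1]$,
\begin{equation}\label{kt}
k_t(s)\sim\frac{\pi e^{(1+s)t}}{s(1+s)},
\end{equation}
and $k_t(s)=O(te^{(\delta-\eta)t})$ on the rest of the spectrum.

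Let $f,g\in C_c(M)$ be nonnegative with integral one. As $\limsup t^{-1}\log(K_tf,f)=\delta$, the spectral measure of $f$ charges $[\delta-1-\eta,\delta-1]$ for every $\eta$. Hence $(K_tf,f)\ge e^{(\delta-o(1))t}$. For fixed $a>0$ and large $t$, \eqref{kt} and the Cauchy-Schwarz inequality give
$$|(K_{t+a}f,g)-e^{\delta a}(K_tf,g)|\le O_a(\eta)\big((K_tf,f)+(K_tg,g)\big)+O(te^{(\delta-\eta)t}).$$
Taking $g=f$ and letting $\eta\to0$, we get $(K_{t+a}f,f)\sim e^{\delta a}(K_tf,f)$. By the triangle inequality, $(K_{t-t_0}f,f)$ and $(K_{t-t_0}g,g)$ are at most $(K_tf,g)$ for some fixed $t_0$. So both diagonal terms are $O((K_tf,g))$, and $(K_{t+a}f,g)\sim e^{\delta a}(K_tf,g)$. If $f$ and $g$ are supported in $\e$-balls around $x$ and $y$, then $\#\{\gamma:d(x,\gamma y)<t\}$ lies between $(K_{t-2\e}f,g)$ and $(K_{t+2\e}f,g)$. Letting $\e\to0$ proves regular variation.

Now $n_{x',y'}(T)\le n_{x,y}(e^{d(x,x')+d(y,y')}T)$. A diagonal argument therefore gives a subsequence along which $n_{x,y}(T_j)/n(T_j)$ has a positive finite limit $\Phi(x,y)=\Phi(y,x)$ for all $x,y$. Lemma \ref{cone} yields $\nu^y$. Its mass is $\Phi(o,y)=\Phi(y,o)=|(\nu^o)_y|$, which gives the last claim.
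\end{proof}

Fix such a subsequence. Let $v\in\br^4$, and let $F$ be a continuous function on $\B\cup\S$ that vanishes near $\{\xi\in\S:\la v,\xi\ra=0\}$. On the support of $F$ we have $|\la v,y\ra|\asymp y_0$ outside a compact subset of $\B$. So Theorem \ref{orb} gives
\begin{equation}\label{test}
\frac1{n(T_j)}\sum_{\gamma:\,|\la v,\gamma x\ra|<sT_j}F(\gamma x)\to s^\delta\int\frac{F(\xi)}{|\la v,\xi\ra|^{\delta}}\,d\nu^x(\xi).
\end{equation}

\begin{Lem}\label{feet}
In the setting of Theorem \ref{orb}, let $\P$ be any $\G$-packing. For $f\in C_c(\Sigma)$,
$$\frac1{n(T_j)}\sum_{\substack{C\in\P\\|\la v_C,x\ra|<sT_j}}f(\pi_C(x))\to s^\delta\sum_{C\in\G\ba\P}\int_{\G_C\ba(\S-C)}\frac{f(\pi_C(\xi))}{|\la v_C,\xi\ra|^{\delta}}\,d\nu^x(\xi).$$
Moreover $\sk_{\nu^x}(\P)>0$ and $N_T(\P)\gg n(T)$.
\end{Lem}
\begin{proof}
For each representative $C$, choose $F_0\in C_c(\hat C)$ whose $\G_C$-translates sum to $f$. Write the circles of its orbit as $\gamma^{-1}C$, and apply \eqref{test} with $v=v_C$ and $F=F_0\circ\pi_C$. As $\P$ is infinite, some $C\in\P$ is not $\G$-invariant, so it does not contain $\Lambda$. Since $\nu^x$ has support $\Lambda$, the limit is positive for some $0\le f\le1$. The original sequence was arbitrary, so $N_T(\P)\gg n(T)$.
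\end{proof}

\section{Bouquets and the proofs of Theorems \ref{m3} and \ref{m5}}
Let $b$ be a bouquet and place $p_b$ at $\infty$. The members of $b$ are parallel lines, and by local finiteness they are equally spaced, say at distance $\sigma_b$. Define $v_b\in\mathcal L$ by $\la v_b,(z,h)\ra=\sigma_b/h$. Then $v_{\gamma b}=\gamma v_b$. For a line $C$ we have $\sinh d((z,h),\hat C)=\dist(z,C)/h$. Hence the curvatures in $b$ are as stated in the introduction, with $\kappa(b)=\la v_b,o\ra$, that is, $v_b=\kappa(b)p_b$. For $C\in b$ and $\gamma o=(z,h)$,
\begin{equation}\label{ratio}
\frac{\Curv(\gamma^{-1}C)}{\kappa(\gamma^{-1}b)}=\frac{\dist(z,C)}{\sigma_b},\qquad\text{and $\pi_C(\gamma o)$ has height at least $\dist(z,C)$.}
\end{equation}
For an integer $Y\ge1$, let $\P_Y$ be the set of $C\in\P$ that belong to a bouquet $b$ with $\Curv(C)\ge Y\kappa(b)$. Put $B(T)=\#\{b:\kappa(b)<T\}$.

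\begin{Lem}\label{bq}
Assume \eqref{star}.
\begin{enumerate}
\item For each $Y$, the points $\pi_C(o)$, $C\in\P-\P_Y$, lie in a compact subset of $\Sigma$.
\item There are finitely many orbits of bouquets, $\inf\kappa>0$, and $B(T)\ll n(c_1T)$ for some $c_1$.
\item For large $Y$, the bouquet in the definition of $\P_Y$ is unique.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix $C\in\P$ and a Dirichlet domain $\mathcal D\subset\hat C$ for $\G_C$. Let $Z\subset C$ be the set of accumulation points at infinity of $\mathcal D\cap\pi_C(\G o)$. Suppose $\pi_C(\gamma_io)\in\mathcal D$ tends to $\xi\in Z$. Then $\gamma_io\to\xi$, so $\xi\in\Lambda$. The ray from the center of $\mathcal D$ to $\xi$ is proper in $\Sigma$, hence in $M$. By \eqref{star}, $\xi$ is bounded parabolic.

Place $\xi$ at $\infty$ and write $\gamma_io=(z_i,h_i)$. The $h_i$ are bounded, so $z_i\to\infty$ while staying at bounded distance from $\Lambda$, and therefore from the orbit $\G_\xi\cdot0$. We claim that $\dist(z_i,C)\to\infty$. If $\G_\xi\cap\G_C$ is nontrivial, then $\mathcal D$ lies in a vertical strip, so the component of $z_i$ along $C$ is bounded. If it is trivial, then $\G_\xi$ acts freely on a discrete family of parallel lines, so it is generated by one translation transverse to $C$. The claim follows in both cases. It implies that $\G_\xi C$ is a bouquet. By \eqref{ratio}, the height of $\pi_C(\gamma_io)$ tends to infinity, and $\gamma_i^{-1}C\in\P_Y$ for large $i$. This proves (1).

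If $\xi$ were not isolated in $Z$, we could choose the sequence above with $\pi_C(\gamma_io)$ of bounded height. So the closed set $Z$ is finite. If $\G_pC$ is any bouquet, the set $\pi_C(\G_po)$ reaches arbitrarily deep into the thin horoball at $p$. Moving such points into $\mathcal D$ by $\G_C$, we find that they eventually lie in the thin horoballs at points of $Z$. Hence $p\in\G_CZ$, and there are finitely many orbits of bouquets.

Fix a bouquet $b$ at $\infty$. Each bouquet in its orbit is $\gamma^{-1}b$ for some $\gamma$ such that $\gamma o=(z,h)$ has $z$ and $h$ bounded. Then $\kappa(\gamma^{-1}b)=\sigma_b/h\asymp\la o,\gamma o\ra$, which completes (2). Finally, if $C\in b$ and $\Curv(C)\ge Y\kappa(b)$ with $Y$ large, then $\pi_C(o)$ lies in the thin horoball at $p_b$ by \eqref{ratio}. This determines $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m3} for $\delta>1$]
By Lemma \ref{bq}(2) and Potter's bounds,
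$$\#\{C\in\P_Y:\Curv(C)<T\}\le2\sum_{i\ge Y}B(T/i)\ll Y^{(1-\delta)/2}\,n(T).$$
This estimate and Lemma \ref{bq}(1) hold with any base point $x$ in place of $o$. We may therefore let $f$ increase to $1$ in Lemma \ref{feet}, and obtain
$$\#\{C\in\P:|\la v_C,x\ra|<sT_j\}/n(T_j)\to s^\delta\sk_{\nu^x}(\P)\in(0,\infty).$$
By Lemma \ref{cone}, $\mu^\P_{T_j}/n(T_j)$ converges to $\widetilde{\nu'}$ for a conformal measure $\nu'$ of mass $\sk_{\nu^o}(\P)$. If $\nu$ is unique, then $\nu'=\sk_\nu(\P)\nu$. Every sequence has such a subsequence $T_j$, so the assertions follow.
\end{proof}

\begin{proof}[The examples with $0<\delta\le1$]
Take closed squares $R_1,R_2,\dots$ in the unit disk of $\mathbb C$, such that $R_m$ is at distance at least $d_m\in(0,1]$ from all the others. Divide $R_m$ into $k_m$ equal squares and put a disk of radius $\rho_m$ at the center of each. Here $k_m$ is an even square with $k_m\asymp\rho_m^{-2\delta}/\log^2\rho_m$, and the small numbers $\rho_m$ will be chosen inductively. Pair the disks in $R_m$, and for each pair take a M\"obius map with these two isometric circles. These maps freely generate a Kleinian group $\G$. Let $\P$ be the orbit of $C=\{|z-4|=1\}$. This circle misses $\Lambda$, and $\gamma C$ has radius $\asymp|\gamma'(4)|$.

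A generator or inverse $g$ from $R_m$ has $|g'(z)|=\rho_m^2/|z-z_g|^2$, where $z_g$ is the center of its isometric disk. Let $z$ be $4$ or a point of one of the disks. The sum of $|g'(z)|^\delta$, over those $g$ from $R_m$ whose isometric disk does not contain $z$, is $O_{R_m}(\rho_m^{2\delta}k_m\log k_m)$. For small $\rho_m$ this is at most $2^{-m-1}$. The chain rule then gives $\sum_\gamma|\gamma'(4)|^\delta\le2$. For smaller exponents the sum over the generators already diverges. So $\G$ has exponent $\delta$, and $\P$ is locally finite.

The group generated from $R_1,\dots,R_{m-1}$ is convex cocompact, hence of divergence type, so its exponent is less than some $\delta_m<\delta$. Arrange that $\rho_m/d_m$ decreases. Every letter of a reduced word contracts, so all elements outside this subgroup satisfy $|\gamma'(4)|\le\rho_m^2/d_m^2$. With $T_m=\rho_m^{-2}$ and an absolute constant $c>0$, we obtain $N_{T_m/c}(\P)\ge k_m$ and $N_{cd_m^2T_m}(\P)\ll T_m^{\delta_m}$, the implied constant being independent of $\rho_m$. Choose $\rho_m$ so small that the ratio of these two counts exceeds $(2/d_m)^m$. This violates Potter's bounds for every index.
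\end{proof}

\begin{proof}[Proof of Theorem \ref{m5}]
Fix a large $Y$. By Lemmas \ref{feet} and \ref{bq}(1), the circles outside $\P_Y$ contribute $O(T^\delta)$. A bouquet $b$ contributes $2T/\kappa(b)+O(Y)$ circles of $\P_Y$ if $\kappa(b)<T/Y$, and none otherwise. By Lemma \ref{bq}(3) no circle is counted twice, and the errors add up to $O(B(T))=O(T^\delta)$.

If $\delta<1$, then $\sum_b\kappa(b)^{-1}$ converges. The circles of each bouquet shrink to $p_b$, so (2) follows by dominated convergence.

Let $\delta=1$, and fix a bouquet $b_0$ at $p$ and a point $x\in\B$. Since $p$ is bounded, there is a continuous $F$, vanishing near $p$, whose $\G_p$-translates sum to $1$ on $\G x\cup(\Lambda-\{p\})$. By \eqref{test},
$$\#\{b\in\G b_0:\la v_b,x\ra<T\}\sim|\nu_x|\,I(b_0)\,n(T),\qquad I(b_0)=\int_{\G_p\ba(\S-\{p\})}\frac{d\nu(\xi)}{\la v_{b_0},\xi\ra}.$$
Lemma \ref{cone} and \eqref{roblin} now give, for $f\in C(\S)$,
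$$\sum_{b\in\G b_0,\ \kappa(b)<T}f(p_b)\sim\frac{2I(b_0)\,\nu(f)}{|m^{\BMS}|}\,T .$$
The circles contributed by $b$ lie within $O(1/\kappa(b))$ of $p_b$. Partial summation against the weight $2T/\kappa(b)$ proves (1).
\end{proof}

\section{Comparison of nearby scales}\label{scales}
In this section $\G$ is finitely generated and $\P$ is tempered. By tameness \cite{Ag,CG} and Canary's filling theorem \cite{Ca3}, the injectivity radius is bounded on the convex core. That is, there is $K$ such that
\begin{equation}\label{inj}
\text{each $x$ in the convex hull of $\Lambda$ has $d(x,\gamma x)\le K$ for some $\gamma\in\G-\{e\}$.}
\end{equation}
Fix any upper half-space model. For $A\subset\mathbb C$, an interval $I\subset(0,\infty)$ and $r>0$, let $m_r(A,I)$ be the number of circles of $\P$ with Euclidean center in $A$ and radius in $rI$.

\begin{Prop}\label{key}
Let $Q_0$ be a square, $I\subset(0,\infty)$ a compact interval, $a>0$, and $I'$ an open interval containing $aI$. For each $0<\e<1$ there is $\eta>0$ such that, for all small $r$,
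$$m_r(Q_0,I')\ge(1-\e)\,a^{-2}\,m_r(Q_0,I)-r^{\eta-2}.$$
\end{Prop}

Squares are taken half-open, and we subdivide $Q_0$ dyadically. For a square $Q$, let $x_Q$ be the point above its center whose height is the side of $Q$. Let $\dep(x)$ be the distance from $x$ to the lifted thick part.

\begin{Lem}\label{thin}
\begin{enumerate}
\item For each $\eta>0$, we have $w(x)\ll_\eta e^{\dep(x)+\eta d(o,x)}$ on all of $\B$.
\item There are $k_0$ and $D$ with the following properties. The $4^{k_0}$ descendants $Q'$ of a square $Q$ after $k_0$ generations satisfy $d(x_Q,x_{Q'})\le D$. If $\dep(x_Q)>D$, then
$$4^{-k_0}\sum_{Q'}e^{\frac32\dep(x_{Q'})}\le e^{\frac32(\dep(x_Q)-1)} .$$
\end{enumerate}
\end{Lem}
\begin{proof}
For the geodesic with endpoints $p$ and $q$, the product $\la p,x\ra\la q,x\ra$ is proportional to $\cosh^2$ of the distance from $x$ to that geodesic. Hence on a thin tube,
\begin{equation}\label{depth}
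e^{\dep(x)}\asymp A\,(\la p,x\ra\la q,x\ra)^{-1/2},
\end{equation}
where $A$ depends on the tube and the implied constants are absolute. The same holds on a thin horoball, with $p=q$.

(1) Let $u=\dep(x)$, and take a maximal $1$-separated set of thick points in a ball of radius $u+O(1)$ around $x$. It has $O(e^{2u})$ elements. Consider a plane through a point $x'$ with $d(x,x')\le1$. If $x'$ is thin, then by \eqref{depth} a ray from $x'$ making angles at least $1/10$ with the directions of $p$ and $q$ reaches the thick part at time $u+O(1)$. A definite proportion of the rays in the plane are of this kind. So the plane passes within distance $1$ of $\gg e^u$ points of our set. This also holds if $x'$ is thick, since then $u\le1$. Double counting gives $e^uw(x)\ll e^{2u}\max w(y)$, the maximum being over our set. As $u\le d(o,x)+O(1)$, temperedness gives the claim.

(2) Scale $Q$ to have side $1$, and consider its descendants after $k$ generations. Put $h=2^{-k}$. Up to a constant factor, $\la p,(z,h)\ra$ equals $(|z-p|^2+h^2)/h$, or $1/h$ if $p=\infty$. If $p$ is at distance at least $1$ from $Q$, then $\la p,x_Q\ra/\la p,x_{Q'}\ra\ll h$. Otherwise the average of the $\frac32$ power of this ratio is
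$$\ll\int_{\mathbb C}\frac{h^{3/2}}{(|z|^2+h^2)^{3/2}}\,d\op{area}(z)\ll h^{1/2}.$$
By \eqref{depth} and Cauchy-Schwarz, the average of $e^{\frac32\dep(x_{Q'})}$ is $\ll2^{-k/2}e^{\frac32\dep(x_Q)}$, provided all the points lie in one thin component. Take $k_0$ large and $D=\max d(x_Q,x_{Q'})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We may assume that $Q_0$ has side $1$. If the claim fails, then along a sequence $r\to0$,
\begin{equation}\label{contra}
m_r(Q_0,I')<(1-\e)a^{-2}m_r(Q_0,I)\qquad\text{and}\qquad m_r(Q_0,I)\ge r^{-2+o(1)}.
\end{equation}
All limits below are along this sequence or a subsequence.

\smallskip\noindent{\it Step 1: good squares.} Call a dyadic square $Q\subset Q_0$ {\it good} if
$$m_r(Q,I')\ge(1-\e/2)a^{-2}m_r(Q,I).$$
Let $X$ be the family of centers of the circles counted by $m_r(Q_0,I)$, and let $X'\subset X$ consist of those lying in no good square. Summing over the maximal good squares and using \eqref{contra}, we get $\#X'\ge\frac\e2\#X$. Let $\vartheta$ and $\vartheta'$ be the uniform probability measures on $X$ and $X'$. Then $\vartheta'\le\frac2\e\vartheta$.

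\smallskip\noindent{\it Step 2: entropy.} Put $J=\lfloor\log_2(1/r)\rfloor$. If $Q$ has generation $J$, the planes counted by $m_r(Q,I)$ pass at bounded distance from $x_Q$. By Lemma \ref{thin}(1) and \eqref{contra},
$$\vartheta(Q)\le4^{-J}e^{\dep(x_Q)+o(J)} .$$
Iterating Lemma \ref{thin}(2) shows that the average of $e^{\frac32\dep(x_Q)}$ over a generation is bounded. Thus $\sum\vartheta(Q)^{3/2}\le2^{-J}e^{o(J)}$, the sum being over generation $J$. Let $\mathsf H_j$ be the entropy of $\vartheta$ for the partition of generation $j$. By Jensen's inequality,
$$\mathsf H_J\ge-2\log\sum\vartheta(Q)^{3/2}\ge J\log4-o(J).$$

Let $\vartheta_Q$ be the normalized restriction of $\vartheta$ to $Q$, rescaled to the unit square $U$. Let $\mathsf D_k(\vartheta_Q)\ge0$ be $k\log4$ minus its entropy at generation $k$. Since $\mathsf H_{j+1}-\mathsf H_j\le\log4$, we have for each fixed $k$
$$\sum_{j<J/2}\ \sum_{Q\text{ of generation }j}\vartheta(Q)\mathsf D_k(\vartheta_Q)\le k(J\log4-\mathsf H_J)=o(J).$$
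The same argument applies to $\vartheta'$.

Choose $j<J/2$ uniformly, and then a square $Q$ of generation $j$ with probability $\vartheta'(Q)$. As $\vartheta'\le\frac2\e\vartheta$, both $\mathsf D_k(\vartheta_Q)$ and $\mathsf D_k(\vartheta'_Q)$ tend to $0$ in probability. So $\vartheta_Q$ and $\vartheta'_Q$ converge weakly, in probability, to Lebesgue measure on $U$.

\smallskip\noindent{\it Step 3: bounded depth.} Choose a descendant $Q'$ of this random square, $k_0$ generations later, according to $\vartheta'$. Since $\dep\ge0$, telescoping in $j$ shows that $\dep(x_{Q'})-\dep(x_Q)$ has expectation at least $-O(1/J)$. Its conditional expectation given $Q$ is always at most $D$. It is at most $-1/2$ when $\dep(x_Q)>D$ and $\vartheta'_Q$ is close to Lebesgue measure, by Lemma \ref{thin}(2) and Jensen's inequality. So the probability that $\dep(x_Q)\le D$ is bounded away from $0$.

We can therefore select squares $Q=Q(r)$, of side at least $\sqrt r$, such that $\dep(x_Q)\le D$ and both $\vartheta_Q$ and $\vartheta'_Q$ converge to Lebesgue measure.

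\smallskip\noindent{\it Step 4: a geometric limit.} Let $\G^{(r)}$ be the conjugate of $\G$ by the similarity taking $Q$ to $U$. The injectivity radius at $x_U$ is bounded below, so we may assume that $\G^{(r)}$ converges geometrically to a discrete group $\G'$. By \eqref{near} and the convergence of $\vartheta_Q$, the limit sets of the groups $\G^{(r)}$ become dense in $U$.

Pick $z$ in the interior of $U$, fixed by no nontrivial element of $\G'$. For small $h$, the point $y_h=(z,h)$ lies on the geodesic joining $z-h$ and $z+h$, so it is a limit of points of the convex hulls. By \eqref{inj} there is $\gamma_h\in\G'-\{e\}$ with $d(y_h,\gamma_hy_h)\le K$. An element that occurred for arbitrarily small $h$ would fix $z$. Hence $\gamma_h\to\infty$ as $h\to0$.

Since $d(\gamma_h^{\pm1}y_1,y_h)\le d(y_1,y_h)+K$, the points $\gamma_h^{\pm1}y_1$ stay in a fixed horoball at $z$, and so converge to $z$. It follows that $\gamma_h^{\pm1}\to z$ locally uniformly off $z$. In particular $\gamma_h^{\pm1}\infty\to z$, and the radius $\varrho$ of the isometric circle of $\gamma_h$ tends to $0$. Now
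$$|\gamma_h'(z')|=\frac{\varrho^2}{|z'-\gamma_h^{-1}\infty|^2},\qquad|\gamma_hz'-\gamma_h\infty|=\frac{\varrho^2}{|z'-\gamma_h^{-1}\infty|}.$$
For $h$ small we thus obtain $\gamma\in\G'$ and a point $z'$ such that $|\gamma'(z')|=a$ and both $z'$ and $\gamma z'$ lie in the interior of $U$.

\smallskip\noindent{\it Step 5: the contradiction.} Take a small dyadic square $V\subset U$ containing $\gamma z'$. There is a compact set $Z\subset U$ with null boundary such that $\gamma Z$ lies in the interior of $V$, $|\gamma'|\,I\subset I'$ on $Z$, and
$$\op{area}(Z)>(1-\e/4)a^{-2}\op{area}(V).$$
Approximate $\gamma$ by elements of $\G^{(r)}$. They preserve the rescaled packing, and the rescaled radii under consideration tend to $0$. Let $V_Q,Z_Q\subset Q$ correspond to $V,Z$. For small $r$ we obtain
$$m_r(V_Q,I')\ge m_r(Z_Q,I)\ge(1-\e/2)a^{-2}m_r(V_Q,I),$$
the second inequality by the convergence of $\vartheta_Q$. So $V_Q$ is good, and $\vartheta'_Q(V)=0$. This contradicts the convergence of $\vartheta'_Q$ to Lebesgue measure.
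\end{proof}

\section{Proof of Theorem \ref{m1}}\label{pf1}
By tameness and \cite{Ca1}, we have $\delta=2$. Write $N_T=N_T(\P)$. Theorem \ref{orb} and Lemma \ref{feet} give $N_T\ge T^{2-o(1)}$.

\begin{proof}[Proof of (1)]
Cover $\S$ by the interiors of two squares in two stereographic charts. Choose $I=[\alpha,\beta]$ so that, for large $T$, every circle with curvature in $[T/2,T)$ is counted by $m_{1/T}(Q_0,I)$ for one of the two squares $Q_0$. Let $a>0$ and $I'=(a\alpha/2,2a\beta)$. For large $T$, the circles counted by $m_{1/T}(Q_0,I')$ have curvature in $[T/(ca),cT/a)$, with $c$ independent of $a$. By Proposition \ref{key}, there is $\eta=\eta(a)\in(0,1)$ with
$$N_T-N_{T/2}\le4a^2\big(N_{cT/a}-N_{T/(ca)}\big)+O_a(T^{2-\eta}).$$
Summing over $T,T/2,T/4,\dots$ gives $N_T\le c'a^2N_{cT/a}+O_a(T^{2-\eta})$, with $c'$ independent of $a$. Since $N_T\ge T^{2-o(1)}$, it follows that
$$\limsup_{T\to\infty}N_{sT}/N_T\ll s^2\qquad\text{uniformly in }s>0 .$$
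So the measures $\mu^\P_T/N_T$ are locally bounded, and each vague limit $\mu$ satisfies $\mu\{0\}=0$. As in Lemma \ref{cone}, $\mu$ is $\G$-invariant, and by \eqref{near} it lives on the cone over $\Lambda$.

In a chart, the center of $C$ and $T$ times its radius are continuous functions of $v_C/T$. They define coordinates in $\mathbb C\times(0,\infty)$ on $\mathcal L$ minus one ray. In these coordinates, $v\mapsto v/a$ multiplies the second coordinate by $a$. Apply Proposition \ref{key} to slightly enlarged boxes, pass to the limit, and let the enlargement and $\e$ tend to $0$. This gives
$$\mu(Q\times aI)\ge a^{-2}\mu(Q\times I)$$
for all closed squares $Q$, compact intervals $I$, and $a>0$. Replacing $a$ by $1/a$ gives equality. So $\mu$ is homogeneous of degree $2$, and we have shown that
\begin{equation}\label{limits}
\text{every vague limit of $\mu^\P_T/N_T$ equals $\tilde\nu$ for a conformal measure $\nu$.}
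\end{equation}
As noted in Section \ref{prelim}, this proves (1).
\end{proof}

\begin{proof}[Proof of (2)]
Consider the open disks in $\Omega$ bounded by circles of $\P$. We claim that they overlap with bounded multiplicity. By \eqref{near} and local finiteness, a compact subset of $\Omega$ meets only finitely many of them. By the Ahlfors finiteness theorem \cite{Ah}, $\G\ba\Omega$ is the union of a compact set and finitely many cusps. Each cusp lifts, in suitable coordinates, to a half-plane $\{\op{Im}z>0\}\subset\Omega$, with $z\mapsto z+1$ in $\G$.

In these coordinates, the height and $\op{Im}z$ are bounded above on $\G o$. So there is $Y>0$ such that every circle of $\P$ meets $\{\op{Im}z<Y\}$. A disk meeting $\{\op{Im}z\ge Y\}$ is then an integer translate of one of the finitely many disks that meet the segment $[iY,iY+1]$. Each of these is bounded or is a horizontal half-plane, because the translates of any other half-plane would cover $\mathbb C$. Their translates have bounded multiplicity, and the claim follows.

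If $d(x,\hat C)\le1$, each disk bounded by $C$ has visual measure $\gg1$ from $x$. Hence $w$ is bounded and $\P$ is tempered. The claim also gives $\sum_{C\in\P}\theta(C)^2<\infty$, so $N_T=o(T^2)$.
\end{proof}

\section{Capacity of a degenerate end}
In this section an {\it end} is a closed, connected, one-ended region $\E$ of infinite volume with compact $C^1$ boundary in a complete hyperbolic $3$-manifold. Two ends are {\it equivalent} if they differ by a relatively compact set. A {\it neck} is a closed connected surface in $\E$ separating $\partial\E$ from infinity. We call $\E$ {\it narrow} if it has necks of bounded intrinsic diameter arbitrarily far from $\partial\E$. For $\lambda>0$ put
$$\cp_\lambda(\E)=\inf\Big\{\int_\E|\nabla u|^2+\lambda u^2:\ u\text{ compactly supported},\ u=1\text{ on }\partial\E\Big\}.$$

\begin{Lem}\label{narrow}
Let $\E$ be narrow. For small $\lambda\ge0$, let $F_\lambda$ be a bounded positive solution of $\Delta F=\lambda F$ on $\E$, with $F_\lambda\to F_0$ locally uniformly as $\lambda\to0$. Let $\chi$ be a smooth function that vanishes near $\partial\E$ and equals $1$ off a compact subset of $\E$. Then $F_0$ has a limit $g>0$ at infinity, and as $\lambda\to0$,
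$$\int_\E(F_\lambda-F_0)\Delta\chi\sim g\,\cp_\lambda(\E),\qquad\cp_\lambda(\E)/\lambda\to\infty .$$
Moreover, equivalent narrow ends have asymptotically equal capacities.
\end{Lem}
\begin{proof}
Take $m$ distant necks, and average $m$ functions that drop from $1$ to $0$ across their unit neighborhoods. This gives cutoff functions $\eta_m\uparrow1$ with $\int|\nabla\eta_m|^2\to0$. A nonnegative subharmonic function $F$ satisfies $\int\eta^2|\nabla F|^2\le4\int F^2|\nabla\eta|^2$ whenever $\eta$ has compact support and $\eta F=0$ on $\partial\E$. Therefore bounded solutions of $\Delta F=\lambda F$ obey the maximum principle on $\E$ and beyond each neck, and $F_\lambda$ has finite energy near infinity. Integrating by parts against $\chi\eta_m$ gives
$$\int F_0\Delta\chi=0,\qquad\int F_\lambda\Delta\chi=\lambda\int F_\lambda\chi .$$

Let $u_\lambda$ be the extremal function for $\cp_\lambda(\E)$. It solves $\Delta u=\lambda u$ with $0<u\le1$. Testing the equation against $u_\lambda-\eta_m$ gives $\cp_\lambda(\E)=\lambda\int u_\lambda$. The functions $\eta_m$ also show that $\cp_\lambda(\E)\to0$. So $u_\lambda\to1$ locally uniformly, and $\cp_\lambda(\E)/\lambda\to\infty$.

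Let $g_i^-$ and $g_i^+$ be the minimum and maximum of $F_0$ on the $i$-th of a sequence of widely spaced necks. The first increases and the second decreases. Harnack's inequality gives $g_{i+1}^+-g_i^-\ll g_{i+1}^--g_i^-\to0$. Hence $F_0$ has a limit $g>0$. Given $\e>0$, we have $|F_\lambda-gu_\lambda|\le\e u_\lambda$ on a fixed distant neck for all small $\lambda$, and so also beyond it. Compact sets contribute $O(\lambda)$ to $\lambda\int F_\lambda$. Thus $\lambda\int F_\lambda\chi\sim g\,\cp_\lambda(\E)$.

For the last claim, pass to an end contained in both, and let $F_\lambda$ be the extremal function of either of the larger ones. Then $g=1$.
\end{proof}

Let $\varphi$ be a pseudo-Anosov map of a closed surface, $N_\varphi$ its hyperbolic mapping torus, and $\omega_\varphi$ the harmonic $1$-form dual to the fiber. Put
$$\tau(\varphi)=\op{vol}(N_\varphi)\int_{N_\varphi}|\omega_\varphi|^2 .$$

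\begin{Def}\label{per}
An end is {\it asymptotically periodic}, of type $\varphi$, if for each $\e>0$ some equivalent end is $(1+\e)$-bi-Lipschitz to an end of the infinite cyclic cover of $N_\varphi$. Such an end is narrow.
\end{Def}

\begin{Lem}\label{periodic}
If $\E$ is asymptotically periodic of type $\varphi$, then $\cp_\lambda(\E)\sim\sqrt{\tau(\varphi)\lambda}$.
\end{Lem}
\begin{proof}
On the cyclic cover write $\omega_\varphi=dH$, with $0$ a regular value of $H$. By Lemma \ref{narrow}, and by symmetry between $H$ and $-H$, it suffices to treat $\E=\{H\ge0\}$. Put $A=\int_{N_\varphi}|\omega_\varphi|^2$, $V=\op{vol}(N_\varphi)$ and $k=\sqrt{\lambda V/A}$. For a continuous function $f$ on $N_\varphi$, we have $2k\int_\E fe^{-2kH}\to\int_{N_\varphi}f$. The function $u=e^{-kH}$ therefore gives $\cp_\lambda(\E)\le(1+o(1))kA$.

For the lower bound, solve $\Delta\psi=|\omega_\varphi|^2-A/V$ on $N_\varphi$, and put $Z=e^{-kH}(\nabla H+k\nabla\psi)$. Then $\op{div}Z=-ke^{-kH}(A/V+O(k))$. By the coarea formula, the inward flux of $Z$ through $\partial\E$ is $A+O(k)$. For each admissible $u$,
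$$A+O(k)=-\int_\E\op{div}(uZ)\le\Big(\int_\E|\nabla u|^2+\lambda u^2\Big)^{1/2}\Big(\int_\E|Z|^2+\lambda^{-1}(\op{div}Z)^2\Big)^{1/2}.$$
The last integral is asymptotic to $A/k$. Hence $\cp_\lambda(\E)\ge(1-o(1))kA$, and $kA=\sqrt{AV\lambda}$.
\end{proof}

\begin{Lem}\label{two}
Some closed surface $S$ has pseudo-Anosov maps $\varphi_1,\varphi_2$ with $\tau(\varphi_1)\ne\tau(\varphi_2)$.
\end{Lem}
\begin{proof}
Take a closed fibered hyperbolic $3$-manifold with first Betti number at least $2$. There is an open cone of cohomology classes whose primitive integral points are fibrations, and on which the Euler characteristic of the fiber is linear \cite{Th}. The squared $L^2$ norm is positive definite, so it is not proportional to the square of a linear form. Hence two of these fibrations have different ratios of $\tau$ to the squared Euler characteristic.

Let $S$ be a common finite cover of the two fibers. Suitable powers of the monodromies lift to maps $\varphi_1,\varphi_2$ of $S$. Taking a power does not change $\tau$, and lifting to a cover of degree $d$ multiplies it by $d^2$. So the two ratios are unchanged.
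\end{proof}

\begin{Prop}\label{osc}
There is a singly degenerate Kleinian group isomorphic to $\pi_1(S)$, without parabolic elements, whose degenerate end $\E$ is narrow and such that $\cp_\lambda(\E)^2/\lambda$ accumulates at both $\tau(\varphi_1)$ and $\tau(\varphi_2)$ as $\lambda\to0$.
\end{Prop}
\begin{proof}
Let $\mathcal F$ be the set of projective measured laminations on $S$ that meet every simple closed curve. It is a $G_\delta$ subset of a compact metric space, hence a Baire space. Every orbit of the mapping class group is dense in it. Fix a conformal structure on $S$. For $\ell\in\mathcal F$, let $M(\ell)$ be the singly degenerate manifold with this conformal boundary and ending lamination $\ell$. It is unique by \cite{BCM}. We use three known facts.
\begin{itemize}
\item The map $\ell\mapsto M(\ell)$ is continuous in the algebraic topology \cite[\S6]{LS}.
\item If an algebraic limit has no parabolic elements and a nonempty domain of discontinuity, then the convergence is also geometric and the limit sets converge \cite{AC}.
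\item If $\ell$ is the attracting lamination of a pseudo-Anosov map $\varphi$, then the degenerate end of $M(\ell)$ is asymptotically periodic of type $\varphi$ \cite[Ch. 3]{Mc}.
\end{itemize}

Let $\E(\ell)$ be the closed unit neighborhood of the convex core of $M(\ell)$. By the first two facts, $\E(\ell)$ and its $C^1$ boundary vary continuously in the geometric topology. For fixed $\lambda$, multiplying by a cutoff function with gradient at most $1/R$ increases $\int|\nabla u|^2+\lambda u^2$ by a factor of at most $(1+1/(R\sqrt\lambda))^2$. So the $R$-neighborhood of the boundary determines the capacity up to this factor. Therefore $\cp_\lambda(\E(\ell))$ is continuous in $\ell$.

Fix $d_0$ larger than the intrinsic diameter of a fiber in each $N_{\varphi_i}$. For $i=1,2$ and $m\ge1$, let $O_{i,m}$ be the set of $\ell$ with the following two properties:
\begin{itemize}
\item $|\cp_\lambda(\E(\ell))^2/\lambda-\tau(\varphi_i)|<1/m$ for some $\lambda<1/m$;
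\item $\E(\ell)$ has a neck carrying $\pi_1(S)$, of diameter less than $d_0$, at distance more than $m$ from the boundary.
\end{itemize}
This set is open. By the third fact and Lemma \ref{periodic}, it contains the attracting laminations of all conjugates of $\varphi_i$, so it is dense. Any $\ell\in\bigcap_{i,m}O_{i,m}$ has the required properties.
\end{proof}

\section{Proofs of Theorems \ref{m2} and \ref{m4}}
Let $\G$ be finitely generated and geometrically infinite, without parabolic elements, and with $\Omega\neq\emptyset$. Suppose that its degenerate ends $\E_1,\dots,\E_k$ are narrow, and choose them disjoint. The rest of $M$ is compactified by the closed surface $\G\ba\Omega$. Choose a small closed disk in $\Omega$ whose translates are disjoint, and such that the half-space over it projects away from the $\E_i$. Let $\P_0$ be the orbit of its boundary circle. Define
$$F_\lambda(x)=\sum_{C\in\P_0}\frac{e^{-\sqrt{1+\lambda}\,d(x,\hat C)}}{\cosh d(x,\hat C)},\qquad G_\lambda=F_0-F_\lambda .$$

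\begin{Prop}\label{flux}
If $\P_0$ has a unique limit distribution, then the limits $\lim_{\lambda\to0}\cp_\lambda(\E_i)/G_\lambda(o)$ exist, are finite, and are not all zero.
\end{Prop}
\begin{proof}
On functions of the distance $d$ to a plane, $\Delta=\partial_d^2+2\tanh d\,\partial_d$. Hence $\Delta F_\lambda=\lambda F_\lambda$ off the planes. Outside the half-spaces, $e^{-d}/\cosh d=1-\tanh d$ is twice the normalized visual measure of the corresponding disk. So $0<F_\lambda\le F_0\le2$ on each $\E_i$. Choose $\chi_i$ on $\E_i$ as in Lemma \ref{narrow}, with values in $[0,1]$, and extend it by zero. That lemma gives $g_i>0$ with
\begin{equation}\label{green}
-\int_MG_\lambda\,\Delta\chi_i\sim g_i\cp_\lambda(\E_i).
\end{equation}

Put $t=\sqrt{1+\lambda}-1$. Then $G_\lambda(x)=\sum_Cf_t(d(x,\hat C))$, where $f_t(d)=(1-e^{-td})e^{-d}/\cosh d$. A termwise comparison gives $G_\lambda(x)\ll G_\lambda(o)+\lambda$ on compact sets. Since $\cp_\lambda(\E_i)/\lambda\to\infty$, \eqref{green} forces $G_\lambda(o)/\lambda\to\infty$.

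Let $\nu$ be the limit distribution and $\Phi(x)=|\nu_x|$. By \eqref{limits},
$$\#\{C:d(x,\hat C)<d\}\sim\Phi(x)\,\#\{C:d(o,\hat C)<d\}\qquad\text{as }d\to\infty .$$
The function $f_t$ decreases on $[1,\infty)$, and $f_t$ and $f_t'$ are $O(\lambda)$ on bounded intervals. Integration by parts therefore gives $G_\lambda(x)/G_\lambda(o)\to\Phi(x)$, with locally uniform bounds. By \eqref{green},
$$g_i\cp_\lambda(\E_i)/G_\lambda(o)\to-\int_M\Phi\,\Delta\chi_i .$$

The function $\Phi$ is positive and harmonic on $M$. It tends to $0$ at $\G\ba\Omega$, because $\nu$ lives on $\Lambda$. Put $\chi=1-\sum\chi_i$. For a small regular value $\e$ of $\Phi$, Green's formula on $\{\Phi>\e\}$ gives
$$-\sum_i\int_M\Phi\,\Delta\chi_i=\int_M\Phi\,\Delta\chi=\int_{\Phi=\e}\chi\,|\nabla\Phi|>0 .$$
So the limits are not all zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m2}]
Let $M_1$ be the manifold of Proposition \ref{osc}, and let $M_2$ be a singly degenerate manifold whose end is asymptotically periodic of type $\varphi_1$. From each, remove the embedded open half-space over a small round disk in the conformal boundary. Glue the two boundary planes by an isometry. This Klein combination gives a complete hyperbolic manifold without cusps, with group $\G\cong\pi_1(S)*\pi_1(S)$ and $\Omega\ne\emptyset$. Its two degenerate ends $\E_1,\E_2$ are isometric to those of $M_1,M_2$.

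As $\lambda\to0$, the ratio $\cp_\lambda(\E_1)/\cp_\lambda(\E_2)$ accumulates at $1$ and at $\sqrt{\tau(\varphi_2)/\tau(\varphi_1)}\ne1$. By Proposition \ref{flux}, $\P_0$ has two different limit distributions. They differ on some round disk $E$ whose boundary is null for both. For this disk, $N_T(\P_0,E)/N_T(\P_0)$ has no limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m4}]
Uniqueness follows from an argument of Sullivan \cite{Su1}. Let $\Phi,\Phi'$ be positive harmonic functions on $M$ that vanish at $\G\ba\Omega$. Harnack's inequality on the necks and the maximum principle give $\Phi\asymp\Phi'$. Put $c=\inf\Phi/\Phi'$. Then $\Phi-c\Phi'$ is nonnegative and not comparable to $\Phi'$, so it vanishes. By Lemma \ref{cone}, there is only one conformal probability measure.

By Theorem \ref{m3}, it remains to find the asymptotic of $n(T)$. The same theorem shows that $\P_0$ has a unique limit distribution, and that $q(d)=e^{-2d}\#\{C\in\P_0:d(o,\hat C)<d\}$ is asymptotic to a positive multiple of $e^{-2d}n(\cosh d)$. Proposition \ref{flux} and Lemma \ref{periodic} give $G_\lambda(o)\sim c_1\sqrt\lambda$ with $c_1>0$. With $t$ as above,
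$$G_\lambda(o)=t\int_0^\infty e^{-td}R(d)\,dd,\qquad R(d)=\sum_{C:\,d(o,\hat C)>d}\frac{e^{-d(o,\hat C)}}{\cosh d(o,\hat C)} .$$
Karamata's Tauberian theorem and the monotone density theorem \cite[\S1.7]{BGT} give $R(d)\sim c_2d^{-1/2}$. Since $q(d+a)\sim q(d)$ for each $a$, integration by parts gives $R(d)\sim4\int_d^\infty q$.

By the proof of Theorem \ref{orb}, $n(\cosh d)$ is asymptotic to a multiple of $(K_df,f)$. By \eqref{kt}, $e^{-2d}(K_df,f)$ is asymptotic to a nonincreasing function of $d$. So the monotone density theorem applies to $q$, and gives $q(d)\sim c_3d^{-3/2}$ with $c_3>0$. Hence $n(T)\sim c_\G T^2(\log T)^{-3/2}$.
\end{proof}

\end{document}
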